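\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\alg}{\mathcal{A}}
\newcommand{\mech}{\mathcal{M}}
\newcommand{\good}{\mathcal{G}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\walk}{\textsc{Walk}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\val}{val}

\title{Bayesian Incentives, Worst-Case Guarantees,\\ and the Cost of Dominant Strategies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Approximation algorithms for social welfare can be made Bayesian incentive compatible (BIC) by black-box reductions, but the known reductions preserve welfare only on average over the prior. We give a polynomial-time reduction that works input by input. For single-parameter agents and a general feasibility constraint that permits serving no one, it turns any worst-case $\beta$-approximation algorithm into an exactly BIC mechanism that is a worst-case $(1+\eps)\beta$-approximation. It also applies to multi-parameter agents with finitely many types.

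We then show that dominant-strategy mechanisms are weaker, whether or not they come from a reduction. For every $c<1/4$ we give an explicit single-parameter problem for which algorithms and BIC mechanisms achieve worst-case factor $1+o(1)$ in polynomial time, while no polynomial-time truthful-in-expectation mechanism achieves factor $n^c$ unless $\mathrm{NP}=\mathrm{RP}$. That problem has divisible allocations. For binary allocations we prove a polynomial gap unconditionally, in a query model. These results answer questions of Hartline and Lucier and of Chawla, Immorlica, and Lucier.
\end{abstract}

\section{Introduction}

\emph{If agents reason about averages, must a mechanism's guarantee be an average too?} Hartline and Lucier~\cite{HL} showed that any algorithm for single-parameter welfare maximization can be made \emph{Bayesian incentive compatible} (BIC) with almost no loss in expected welfare. The traditional standard in algorithmic mechanism design asks for more on two counts. The approximation should hold on every input, and truthtelling should be a dominant strategy, that is, the mechanism should be \emph{ex post incentive compatible} (IC). Hartline and Lucier asked whether either can be had in general. As their main open problem, they asked whether efficient BIC and IC mechanisms differ in the approximation factors they can attain. We settle these questions for worst-case approximation: \emph{Bayesian incentives cost essentially nothing, and dominant strategies can cost a polynomial factor.}

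The main earlier progress is due to Chawla, Immorlica, and Lucier~\cite{CIL}, who proved that no black-box reduction meets both demands at once. They left open whether a reduction can be BIC and preserve the worst-case factor. Their theorem also concerns reductions only, so it allows that every particular single-parameter problem has an IC mechanism as good as its best algorithm. They identified the existence of a problem with a true gap as an important and much-studied open question.

The known BIC reductions replace each bid by a surrogate with the same distribution and run the algorithm on the surrogates. This preserves expected welfare, but on a given input the outcome may be poor. One could also run the algorithm on the true bids and keep the better outcome, but that comparison destroys the incentives. We show that a long sequence of such comparisons restores them. The reduction has three steps.
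\begin{enumerate}
\item Before seeing the bids, learn a weight for each incentive constraint.
\item Starting from the bids, take a random walk on valuation profiles. Each step changes an agent's value, at a rate set by the weights. Stop at a random time.
\item Retrace the walk, carrying one allocation. At each profile run the algorithm, and adopt its allocation if it is better for that profile than the one being carried.
\end{enumerate}
The last comparison takes place at the true bids, so welfare is preserved on every input. For incentives, we add up the comparisons over the stationary distribution of the walk. The welfare terms cancel, and what remains says that the \emph{weighted sum} of the incentive constraints nearly holds. Online learning of the weights then makes each constraint nearly hold, and a small admixture of a strictly truthful mechanism removes the error.

Our results are as follows.
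\begin{itemize}
\item For finite type spaces, including multi-parameter ones, any algorithm yields an $\eta$-BIC mechanism with \emph{no} loss of welfare on \emph{any} input (Theorem~\ref{t:finite}).
\item For binary single-parameter feasibility problems in which the empty allocation is feasible, any worst-case $\beta$-approximation yields an exactly BIC worst-case $(1+\eps)\beta$-approximation (Corollary~\ref{c:worst}). The reduction is fully polynomial and needs only samples from the prior.
\item In that same class of problems, an IC mechanism needs $2^{n^{\Omega(1)}}$ queries to beat a polynomial factor, even when it may query both a $(1+o(1))$-approximation algorithm and the feasibility constraint (Theorem~\ref{t:query}).
\item Unless $\mathrm{NP}=\mathrm{RP}$, there is an explicit single-parameter problem with a polynomial gap between IC mechanisms on one side and algorithms and BIC mechanisms on the other (Theorem~\ref{t:explicit}). Like the construction of~\cite{CIL}, it has divisible allocations and values bounded away from zero.
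\end{itemize}
Both lower bounds apply to randomized mechanisms that are truthful only in expectation. They concern worst-case factors, and their feasibility constraints are not downward closed.

\paragraph*{Related Work}
The reduction of~\cite{HL} was extended to multi-parameter agents by Hartline et al.~\cite{HKM} and Bei and Huang~\cite{BH}, and made exactly BIC in general by Dughmi et al.~\cite{DHKN}. All of these preserve expected welfare. Gergatsouli et al.~\cite{GLT} show that running time polynomial in a succinct description of a multi-parameter type space is out of reach. Reductions with worst-case guarantees are known under structural assumptions: for packing problems with an integrality-gap verifier~\cite{LS} or a fully polynomial approximation scheme~\cite{DR}, and for symmetric single-parameter problems~\cite{HWZ}.

The lower bound of Chawla et al.~\cite{CIL} uses divisible allocations and two possible values. It relies on the reduction being truthful also for algorithms that are far from optimal. Pass and Seth~\cite{PS} extend it, assuming one-way functions, to reductions that are given the feasibility constraint. Suksompong~\cite{Suk} studies downward-closed settings. Gaps between algorithms and all IC mechanisms are known for multi-parameter problems~\cite{PSS,Dob,DuV,DV1}. To our knowledge none was known for single-parameter welfare maximization. Without computational limits there is no gap, since exact welfare maximization is IC.

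We borrow several tools. The stair algorithm that removes small non-monotonicities is from~\cite{HL}, and unbiased estimation of payments is from~\cite{APTT}. Viewing weights on incentive constraints as flows goes back to cyclic monotonicity~\cite{Roc} and is central to~\cite{CDevW}. Building a mechanism as a mixture of responses to dual weights is in the spirit of~\cite{CDW}. Our lower bounds use the observation of~\cite{CIL} that agents who always receive the same amount transmit monotonicity over long distances. List decoding was used to turn hidden sets into computational hardness by Dobzinski and Vondr\'ak~\cite{DV2}.

\paragraph*{Organization}
Section~\ref{s:model} gives the model. Section~\ref{s:finite} presents the reduction for finite type spaces, where the main idea is easiest to see, and Section~\ref{s:cont} adapts it to continuous values. Sections~\ref{s:query} and~\ref{s:explicit} prove the two separations. Section~\ref{s:conc} lists what remains open.

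\section{Model and Definitions}\label{s:model}

\paragraph*{Algorithms}
In a \emph{single-parameter} setting there are $n$ agents with values $v_i\in[0,1]$. An allocation is a vector $x\in[0,1]^n$ with a cost $c(x)\in[0,\infty]$. Its \emph{welfare} at the profile $v$ is $W(v,x)=v\cdot x-c(x)$. In a \emph{feasibility setting} every cost is $0$ (feasible) or $\infty$. In a \emph{binary} setting allocations lie in $\{0,1\}^n$, and we identify them with sets of agents. We write $v(X)=\sum_{i\in X}v_i$. In a \emph{multi-parameter} setting the outcomes form an arbitrary set, a type $v_i$ is a function from outcomes to $[0,1]$, and $W(v,x)=\sum_i v_i(x)-c(x)$.

An algorithm $\alg$ maps profiles to outcomes and may be randomized. We write $\alg(v)$ for its expected welfare at $v$, and $\OPT(v)$ for the optimum. It is a \emph{worst-case $\beta$-approximation} if $\alg(v)\ge\OPT(v)/\beta$ for every $v$. As in~\cite{HL}, we assume that $\alg$ never returns an outcome of negative welfare. This is automatic in feasibility settings, and is without loss whenever the empty allocation is free.

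\paragraph*{Mechanisms}
A mechanism $\mech$ is an algorithm together with payments. Agents maximize expected value minus expected payment, and their types are drawn from a product distribution $F$. The mechanism is \emph{$\eta$-BIC} if no type of any agent gains more than $\eta$ by misreporting when the others report truthfully. It is \emph{BIC} if this holds with $\eta=0$. It is \emph{IC} if truthtelling is optimal against every fixed profile of other reports, in expectation over the mechanism's coins.

\begin{theorem}[Myerson~\cite{Mye}]\label{t:myerson}
Consider a single-parameter mechanism with allocation rule $x$.
\begin{itemize}
\item If it is IC, then $\E[x_i(z,v_{-i})]$ is non-decreasing in $z$ for all $i$ and $v_{-i}$.
\item It is BIC if each $x_i(z)=\E_{v_{-i}\sim F}[x_i(z,v_{-i})]$ is non-decreasing and the expected payment for bid $z$ is $z\,x_i(z)-\int_0^z x_i(y)\,dy$.
\end{itemize}
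\end{theorem}

\paragraph*{Computation}
A reduction may run $\alg$ on any profile, evaluate the values and cost of an outcome, and draw samples from $F$. It has no other knowledge of $F$ or of the cost function. The samples count among the mechanism's coins. Running times are expectations over these coins, and the bounds hold for every bid profile.

\section{Reduction: Finite Types}\label{s:finite}

In this section each agent has an explicit list of at most $k$ types, which may be multi-parameter.

\begin{theorem}\label{t:finite}
For any algorithm $\alg$ and any $\eta>0$ there is an $\eta$-BIC mechanism $\mech$ with $\mech(v)\ge\alg(v)$ for every profile $v$. It uses $\alg$ as a black box and runs in time polynomial in $n$, $k$, and $1/\eta$.
\end{theorem}

Call the types \emph{$\sigma$-separated} if, for any two types $t\ne t'$ of one agent, we are given outcomes $o,o'$ of cost zero with $t(o)-t(o')\ge t'(o)-t'(o')+\sigma$. In a combinatorial auction it suffices to know a bundle whose value differs by at least $\sigma$ between the two types.

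\begin{corollary}\label{c:finite}
For $\sigma$-separated types and any $\eps\in(0,1)$, the mechanism can be made exactly BIC with $\mech(v)\ge(1-\eps)\alg(v)$ for every $v$, in time polynomial in $n$, $k$, $1/\eps$, and $1/\sigma$.
\end{corollary}

The proof has two parts. A random walk satisfies any one weighted sum of the incentive constraints, and a learning procedure passes from one sum to all of them. We state both parts in a form that we can reuse in Section~\ref{s:cont}.

\subsection{The Walk}

\begin{definition}[$\walk$]
Let $Q$ be a Markov chain on a finite set of profiles and let $\rho\in(0,1/2]$. On input $v$, the algorithm $\walk(\alg,Q,\rho)$ does the following.
\begin{enumerate}
\item Run $\alg$ on $v$ to obtain $y$. With probability $\rho$, return $y$.
\item Otherwise draw $v'\sim Q(v,\cdot)$ and run $\walk(\alg,Q,\rho)$ on $v'$ to obtain $y'$.
\item Return whichever of $y$ and $y'$ has larger welfare at $v$.
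\end{enumerate}
\end{definition}

The walk makes $1/\rho$ calls to $\alg$ in expectation, and its expected welfare at $v$ is at least $\alg(v)$. All of its incentive properties come from the next inequality.

\begin{lemma}\label{l:walk}
Let $x(v)$ be the output of the walk on $v$. If $\pi\ge0$ satisfies $\pi Q=\pi$, then
\[
\Gamma:=\sum_{v,v'}\pi(v)Q(v,v')\,\E\big[W(v',x(v'))-W(v,x(v'))\big]\ \ge\ -2\rho\sum_v\pi(v)\OPT(v).
\]
\end{lemma}

\begin{proof}
The outcome returned in Step~1 has non-negative welfare, and the outcome returned in Step~3 is at least as good at $v$ as $y'$. Hence
\[
\E[W(v,x(v))]\ge(1-\rho)\sum_{v'}Q(v,v')\,\E[W(v,x(v'))].
\]
Let $L=\sum_v\pi(v)\E[W(v,x(v))]$. Multiply the inequality by $\pi(v)$ and sum over $v$. Since $\pi Q=\pi$, we get $L\ge(1-\rho)(L-\Gamma)$. So $\Gamma\ge-\rho L/(1-\rho)\ge-2\rho L$, and $L\le\sum_v\pi(v)\OPT(v)$.
\end{proof}

\subsection{Learning the Weights}

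A \emph{test} $e$ consists of an agent $i$, two of its types $t,t'$, and an efficiently computable function $a$ from outcomes to $[0,1]$. For an allocation rule $x$ and a product distribution $f$, its \emph{margin} is
\[
g_e(x,f)=\E_{v_{-i}\sim f}\big[a(x(t,v_{-i}))-a(x(t',v_{-i}))\big].
\]
Fix $N$ tests, and let $g$ be the vector of their margins. Fix an explicitly given polytope $\Lambda$ of probability vectors on the tests. Let $\eta\in(0,1)$ and $\phi=\eta/(2nk)$. Call an explicitly given product distribution \emph{smooth} if every type of every agent has probability at least $\phi$.

\begin{lemma}\label{l:learn}
Suppose that for every smooth $f$ and every $\lambda\in\Lambda$ we can run a rule $x^{\lambda,f}$ with $\lambda\cdot g(x^{\lambda,f},f)\ge-\eta$. Then we can draw a random pair $(\lambda,f)$, without looking at the bids, with the following property. The rule $\bar x$ that draws this pair and runs $x^{\lambda,f}$ satisfies
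\[
\mu\cdot g(\bar x,F)\ge-4\eta\qquad\text{for all }\mu\in\Lambda.
\]
The number of samples, runs, and other steps is polynomial in $n$, $k$, $N$, and $1/\eta$.
\end{lemma}

\begin{proof}
Draw $m=\lceil kn^2/\eta^2\rceil$ samples from $F$. The empirical distribution of agent $i$ has expected total variation distance at most $\frac12\sqrt{k/m}\le\eta/(2n)$ from $F_i$. Let $f_i$ be its mixture with the uniform distribution, giving the latter weight $\eta/(2n)$. Then $f$ is smooth, and its expected distance from $F$ is at most $\eta$.

Now run online gradient descent~\cite{Zin} for $T=\lceil2N/\eta^2\rceil$ rounds with step size $\alpha=\eta/N$, from any $\lambda_1\in\Lambda$. In round $j$, use one sample from $f$ and two runs per test to form an unbiased estimate $\hat g_j\in[-1,1]^N$ of $g(x^{\lambda_j,f},f)$. Let $\lambda_{j+1}$ be the Euclidean projection of $\lambda_j-\alpha\hat g_j$ onto $\Lambda$. For every $\mu\in\Lambda$,
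\[
\|\lambda_{j+1}-\mu\|^2\le\|\lambda_j-\mu\|^2-2\alpha(\lambda_j-\mu)\cdot\hat g_j+\alpha^2N.
\]
Summing, and using $\|\lambda_1-\mu\|^2\le2$, gives $\frac1T\sum_j(\lambda_j-\mu)\cdot\hat g_j\le\frac1{\alpha T}+\frac{\alpha N}2\le\eta$. Let $\lambda$ be uniform among $\lambda_1,\dots,\lambda_T$. Taking expectations and using the hypothesis, $\E[\mu\cdot g(x^{\lambda,f},f)]\ge-2\eta$. Evaluating a margin under $F$ instead of $f$ changes it by at most twice their distance. Therefore $\mu\cdot g(\bar x,F)=\E[\mu\cdot g(x^{\lambda,f},F)]\ge-4\eta$.
\end{proof}

\subsection{The Mechanism}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
Assume $\eta\le1/5$. Take one test $(i,t,t')$ for each agent and each ordered pair of distinct types, with $a=t$. Its margin is the value that type $t$ gives up by reporting $t'$. View the test as an arc from $t$ to $t'$. Let $\Lambda$ consist of the circulations of total weight one, so that $\sum_{t'}\lambda_{itt'}=\sum_{t'}\lambda_{it't}$ for all $i$ and $t$.

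Given $\lambda$ and a smooth $f$, let $Q$ move from $(t,v_{-i})$ to $(t',v_{-i})$ with probability $\phi\lambda_{itt'}/f_i(t)$. The probabilities out of a profile sum to at most one, and $Q$ stays put with the remaining probability. Under $f$, the flow along this move is $\phi\lambda_{itt'}f_{-i}(v_{-i})$. Since $\lambda$ is a circulation, $fQ=f$.

Let $x^{\lambda,f}$ be $\walk(\alg,Q,\rho)$ with $\rho=\eta\phi/(2n)$, and let $U_i(t,t')=\E_{v_{-i}\sim f}[t(x^{\lambda,f}(t',v_{-i}))]$. Apply Lemma~\ref{l:walk} with $\pi=f$. The costs and the other agents' values cancel, so
\[
\Gamma=\phi\sum_{i,t,t'}\lambda_{itt'}\big(U_i(t',t')-U_i(t,t')\big)
=\phi\sum_{i,t,t'}\lambda_{itt'}\big(U_i(t,t)-U_i(t,t')\big)=\phi\,\lambda\cdot g(x^{\lambda,f},f).
\]
The middle equality again uses that $\lambda$ is a circulation. As $\OPT\le n$, we obtain $\lambda\cdot g(x^{\lambda,f},f)\ge-\eta$. Lemma~\ref{l:learn} now gives a rule $\bar x$ under which every directed cycle of tests has average margin at least $-4\eta$. This rule is a mixture of walks, so its welfare at each $v$ is at least $\alg(v)$.

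It remains to set payments. Write $g=g(\bar x,F)$. From independent runs of $\bar x$, compute estimates $\hat g\in[-1,1]^N$ that are all within $\eta$ of $g$ with probability at least $1-\eta$. Give arc $e$ length $\hat g_e+5\eta$. If there is a negative cycle, charge nothing. Otherwise let $p_i(t)$ be the length of a shortest path starting at $t$, plus any constant depending only on $i$. When the estimates are accurate there is no negative cycle, and $p_i(t)-p_i(t')\le g_{itt'}+6\eta$. In every case $p_i(t)-p_i(t')\le2\le g_{itt'}+3$. Thus $\E[p_i(t)-p_i(t')]\le g_{itt'}+9\eta$, and the mechanism is $9\eta$-BIC. Rescaling $\eta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:finite}]
Consider the following auxiliary mechanism. Pick a test $(i,t,t')$ uniformly and take its outcomes $o,o'$. Offer agent $i$ outcome $o'$ for free, or outcome $o$ at a price midway between $t(o)-t(o')$ and $t'(o)-t'(o')$. Implement the option that its reported type prefers. No agent ever gains by lying. Type $t$ loses at least $\sigma/2$ by reporting $t'$ when this test is picked, which happens with probability at least $1/(nk^2)$. Run the auxiliary mechanism with probability $\eps$, and otherwise run the mechanism of Theorem~\ref{t:finite} with $\eta=\eps\sigma/(2nk^2)$.
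\end{proof}

\section{Reduction: Continuous Values}\label{s:cont}

We return to single-parameter agents, now with an arbitrary product prior on $[0,1]^n$. A profile has \emph{precision $B$} if its non-zero values are all at least $2^{-B}$. This holds in particular for values written with $B$ bits.

\begin{theorem}\label{t:cont}
Suppose that for each agent $i$ we are given allocations $S^i,T^i$ of cost at most $C$ with $S^i_i-T^i_i\ge\sigma>0$. For any algorithm $\alg$, any $\eps\in(0,1/2)$, and any $B\ge1$, there is a BIC and ex post individually rational mechanism $\mech$ with the following guarantee. For every profile $v$ of precision $B$ there is a profile $u$ such that
\[
\mech(v)\ge(1-\eps)\alg(u)-\eps C
\qquad\text{and}\qquad
(1-\eps)v_i-\frac{\eps}{n}\max_jv_j\le u_i\le v_i\quad\text{for all }i.
\]
The mechanism uses $\alg$ as a black box and runs in time polynomial in $n$, $B$, $1/\eps$, and $1/\sigma$.
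\end{theorem}

With general costs, a worst-case $\beta$-approximation therefore gives $\mech(v)\ge\OPT(v)/\beta-\eps(3n+C)$. In binary feasibility settings we can find the allocations $S^i,T^i$ ourselves, and the loss is multiplicative.

\begin{corollary}\label{c:worst}
Consider a binary feasibility setting in which the empty allocation is feasible. Any worst-case $\beta$-approximation $\alg$ yields a BIC mechanism with $\mech(v)\ge\OPT(v)/((1+\eps)\beta)$ on every profile of precision $B$. The running time is polynomial in $n$, $B$, and $1/\eps$, and also in $\beta$ if $\alg$ is randomized.
\end{corollary}

It is not enough to round the values and apply Corollary~\ref{c:finite}. A multiplicative guarantee requires a geometric grid, whose smallest values are exponentially close together. The walk would have to move small values exponentially faster than large ones. We avoid this by letting it forget values that are negligible next to the current maximum, and by measuring each step relative to that maximum.

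\subsection{Rounding and Censoring}

Round each bid down to the grid $z_0=0$, $z_j=(1+\eps)^{j-k}$ for $1\le j\le k$, where $k=O(B/\eps)$ is chosen so that $z_1\le2^{-B}$. Note that $z_j-z_{j-1}\ge\eps z_j/2$ for all $j\ge1$. Set
\[
\eta=\frac{\eps\sigma}{4nk},\qquad
\phi=\frac{\eta}{2n(k+1)},\qquad
\nu=\frac{\eps\eta}{4n},\qquad
\kappa=\frac{\eps\nu\phi}{2},\qquad
\rho=\frac{\kappa\eta}{4n}.
\]

\begin{definition}[censoring]
The \emph{height} of a grid profile $v$ is $h(v)=\max(z_1,v_1,\dots,v_n)$. The \emph{censored profile} $[v]$ replaces every value below $\nu h(v)$ by zero.
\end{definition}

Censoring preserves height. The grid profiles with $[v]=u$ form a product set: $v_i=u_i$ where $u_i>0$, and $v_i<\nu h(u)$ elsewhere. So a smooth distribution is easy to sample conditioned on $[v]=u$.

Take one test $e=(i,j)$ for each agent $i$ and each $1\le j\le k$, with $t=z_j$, $t'=z_{j-1}$, and $a(x)=x_i$. Let $\Lambda$ be the set of all probability vectors on these tests. An \emph{$e$-edge} is a pair of grid profiles $v^-=(z_{j-1},v_{-i})$ and $v^+=(z_j,v_{-i})$. It is \emph{live} if $z_j\ge\nu h(v^+)$, and its \emph{length} is then $\Delta=[v^+]_i-[v^-]_i$.

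\begin{lemma}\label{l:edge}
If an edge is not live then $[v^+]=[v^-]$. If it is live then
\[
\Delta\ge\frac{\eps\nu}{2}h(v^+)\ge\frac{\eps\nu}{2}h(v^-)
\qquad\text{and}\qquad
\sum_{l\ne i}\big|[v^+]_l-[v^-]_l\big|\le\frac{2n\nu}{\eps}\Delta.
\]
\end{lemma}

\begin{proof}
If $z_j<\nu h(v^+)$, another agent attains the height. The two heights then agree, and agent $i$ is censored in both profiles. For a live edge, $\Delta\ge z_j-z_{j-1}\ge\eps z_j/2\ge\eps\nu h(v^+)/2$. A coordinate $l\ne i$ can differ only if the height rises to $z_j$ and $l$ becomes censored. In that case $v_l<\nu z_j\le2\nu\Delta/\eps$.
\end{proof}

\subsection{The Censored Walk}

Fix $\lambda\in\Lambda$ and a smooth distribution $f$ on grid profiles.

\begin{definition}[censored chain]
From a censored profile $u$, the chain $Q$ moves as follows.
\begin{enumerate}
\item Draw $v\sim f$ conditioned on $[v]=u$.
\item For each test $e=(i,j)$ that has a live edge $\{v,v'\}$ at $v$, of length $\Delta$, move to $[v']$ with probability $\kappa\lambda_eh(v)/(\Delta f_i(v_i))$. With the remaining probability, stay at $u$.
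\end{enumerate}
\end{definition}

Each test has at most one edge at $v$, and by Lemma~\ref{l:edge} that edge is taken with probability at most $\lambda_e$. So the chain is well defined. Let $x^{\lambda,f}(v)$ be the output of $\walk(\alg,Q,\rho)$ on $[v]$.

\begin{lemma}\label{l:censored}
$\lambda\cdot g(x^{\lambda,f},f)\ge-\eta$.
\end{lemma}

\begin{proof}
Give a live $e$-edge the weight $\omega=\kappa\lambda_ef_{-i}(v_{-i})/\Delta$, and let $\pi(u)=\Pr_f[[v]=u]/h(u)$. For $u\ne u'$, the product $\pi(u)Q(u,u')$ is the total weight of the live edges whose ends censor to $u$ and $u'$. This is symmetric in $u$ and $u'$, so $\pi Q=\pi$. Since $\OPT(u)\le nh(u)$, Lemma~\ref{l:walk} gives $\Gamma\ge-2\rho n$.

Write $x(v)=\E[x^{\lambda,f}(v)]$. Pairing the two directions of each edge and then applying Lemma~\ref{l:edge},
\begin{align*}
\Gamma&=\sum_{\text{live edges}}\omega\,\big([v^+]-[v^-]\big)\cdot\big(x(v^+)-x(v^-)\big)\\
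&\le\kappa\sum_{\text{live edges}}\lambda_ef_{-i}(v_{-i})\Big(x_i(v^+)-x_i(v^-)+\frac{2n\nu}{\eps}\Big)
\ \le\ \kappa\Big(\lambda\cdot g(x^{\lambda,f},f)+\frac{2n\nu}{\eps}\Big).
\end{align*}
The last step uses $x(v^+)=x(v^-)$ on edges that are not live. Hence $\lambda\cdot g(x^{\lambda,f},f)\ge-2\rho n/\kappa-2n\nu/\eps=-\eta$.
\end{proof}

\subsection{Exact Incentive Compatibility}

\begin{proof}[Proof of Theorem~\ref{t:cont}]
Apply Lemmas~\ref{l:learn} and~\ref{l:censored} to the distribution of rounded values, which has $k+1$ types per agent. We obtain a rule $\bar x$ all of whose margins are at least $-4\eta$. The mechanism rounds the bids and runs $\bar x$ with probability $1-\eps$. With probability $\eps$ it runs the stair algorithm of~\cite{HL}: pick $i$ uniformly and, if its rounded bid is $z_j$, return $S^i$ with probability $j/k$ and $T^i$ otherwise. Every margin of the stair algorithm is at least $\sigma/(nk)$. So every margin of the mixture is at least $\eps\sigma/(nk)-4\eta=0$, and each $x_i(z)$ is non-decreasing on $[0,1]$.

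To charge agent $i$, draw $z$ uniformly from $[0,v_i]$ and run the allocation rule independently on $(z,v_{-i})$ to obtain $x'$. If $x$ is the actual allocation, the agent pays $v_i(x_i-x_i')$. This has the expectation required by Theorem~\ref{t:myerson} and leaves a truthful agent with utility $v_ix_i'\ge0$.

Finally, let $u$ be the rounded and censored bid profile. It satisfies the stated bounds because $\nu\le\eps/n$. The walk's output has expected welfare at least $\alg(u)$ at $u$, and hence also at $v\ge u$. The stair algorithm has welfare at least $-C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:worst}]
Let $T^i$ be empty. To find $S^i$, run $\alg$ on the profile in which $i$ has value one and all others have value zero. If some feasible set contains $i$, then $\alg$ serves $i$ with probability at least $1/\beta$. One run suffices if $\alg$ is deterministic. Otherwise, $\lceil\beta\ln(n/\eps)\rceil$ runs per agent succeed for all such agents with probability at least $1-\eps$.

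If no $S^i$ is found, fix agent $i$'s bid at zero and charge it nothing. Apply Theorem~\ref{t:cont} to the remaining agents, with $\sigma=1$ and $C=0$. The result is BIC however the search turns out. If the search succeeds, the discarded bids do not affect $\OPT(v)$. Each remaining value is at most $\OPT(v)$, so $\OPT(u)\ge(1-2\eps)\OPT(v)$. Thus $\mech(v)\ge(1-\eps)^2(1-2\eps)\OPT(v)/\beta$, and we rescale $\eps$.
\end{proof}

\section{Separation: Black-Box Model}\label{s:query}

We now show that IC mechanisms cannot match Corollary~\ref{c:worst}. Here a mechanism learns about its setting through two kinds of \emph{query}. It may run $\alg$ on any profile in $[0,1]^n$, and it may ask whether a given set is feasible. Its computation is otherwise unlimited.

\begin{theorem}\label{t:query}
Let $r$ be a sufficiently large integer and $n=r^{30}$. There is a family of binary feasibility settings on $n$ agents with the following properties.
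\begin{itemize}
\item In each setting the empty allocation is feasible, and $\alg$ is a deterministic worst-case $(1+2/r)$-approximation on all of $[0,1]^n$.
\item Suppose a mechanism makes at most $e^{r/4}$ queries in expectation, and is feasible and IC in every setting of the family. Then $\mech(v)\le9\OPT(v)/r$ in some setting, at some $v\in\{0,1\}^n$ with $\OPT(v)>0$.
\end{itemize}
\end{theorem}

By Corollary~\ref{c:worst}, for every product prior a BIC mechanism achieves factor $1+O(1/r)$ on this family with polynomially many queries.

The idea is as follows. Most of the welfare comes from a set $P$, which can be served on its own or as part of a slightly larger set $S$. The set $S$ includes a group $K$ that can hardly be served in any other way. On one distribution of bids the mechanism can find $S$ but not $P$. After a small fraction of $K$ raise their bids, it can find $P$ but not $S$. Monotonicity forbids it to abandon $K$ so quickly, so it must pass up $S$ from the start. The difficulty is to hide these sets behind an algorithm that is nearly optimal on every profile the mechanism might try.

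\subsection{The Construction}

Let $s=r^{14}$, and fix a partition of the agents into $r^{13}$ \emph{blocks} of size $r^{17}$. A setting is specified by disjoint sets $P,R,K_1,K_2$. Write $K=K_1\cup K_2$ and $S=P\cup R\cup K$. A set $Z$ is feasible if $Z=X\cup Y$, where $|Y|\le s$ and one of the following holds:
\begin{enumerate}
\item[(i)] $X$ is empty or a block, and $|Z\cap K|\le r$;
\item[(ii)] $X=P$, and $|Z\cap(R\cup K)|\le r$;
\item[(iii)] $X=S$.
\end{enumerate}
We then say that $Z$ is of kind (i), (ii), or (iii). A set may be of more than one kind.

Fix a profile $u$. Let $X^+$ consist of $X$ and the $s$ highest-valued agents outside $X$ (all of them if there are fewer), and let $\val(X)=u(X^+)$. Let $C$ be a block maximizing $\val$, and let $b=\val(C)$. Ties are broken by index. Let $t$ be the $s$-th largest value in $u$, and put $w_i=\min(u_i/t,1)$, or $w=0$ if $t=0$. The objects $C$, $b$, $t$, and $w$ depend only on $u$.

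\begin{lemma}\label{l:val}
We have $st\le\val(\emptyset)\le b$, $\ \sum_iu_i\le r^{13}b$, and $\OPT(u)\le\max(b,\val(S))$. If $X\subseteq X'$ then $\val(X')\le\val(X)+t\,w(X'\setminus X)$.
\end{lemma}

\begin{proof}
The first three claims follow from $\val(X)=\max_{|Y|\le s}u(X\cup Y)$. For the last, let $t'\le t$ be the $s$-th largest value outside $X$, or zero if there is none. For every set $X'$,
\[
\val(X')\le u(X')+st'+\sum_{i\notin X'}\max(u_i-t',0),
\]
with equality for $X'=X$. Subtracting gives $\val(X')-\val(X)\le\sum_{i\in X'\setminus X}\min(u_i,t')\le t\,w(X'\setminus X)$.
\end{proof}

Call $u$ \emph{balanced} if $|w(K_1)-w(K_2)|\le r^7$ and $|w(R)-r^{-3}w(P)|\le r^7$.

\begin{definition}[the algorithm $\alg$]
On input $u$:
\begin{enumerate}
\item If $u$ is balanced, propose $C^+$ if $\val(S)\le(1+2/r)b$, and $S^+$ otherwise.
\item If $u$ is not balanced, propose $C^+$ if $\val(P)\le(1+1/r)b$, and $P^+$ otherwise.
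\item Return the proposal if it is feasible and has welfare at least $\OPT(u)/(1+2/r)$. Otherwise return the lexicographically first optimal set of kind (i) or (iii).
\end{enumerate}
\end{definition}

Every set of kind (ii) lies inside one of kind (iii), so the set required in Step~3 exists. Thus $\alg$ is a worst-case $(1+2/r)$-approximation in every setting.

We choose the setting and a profile $v\in\{0,1\}^n$ at random, independently across agents. An agent joins $P$ with probability $r^{-15}$, and each of $R,K_1,K_2$ with probability $r^{-18}$. Its value is one with probability $1/2$ in $P\cup R\cup K_2$, with probability $\theta$ in $K_1$, and with probability $r^{-4}$ outside $S$. We compare $\theta=1/2$ with $\theta=1/2+r^{-2}$. Let $\good$ be the event that
\begin{itemize}
\item each of $R,K_1,K_2$ has size between $r^{12}/2$ and $2r^{12}$, and $|S|\le2r^{15}$;
\item $v(P)\ge r^{15}/3$, $\ \sum_iv_i\le2r^{26}$, and every block has total value at most $s$.
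\end{itemize}
By Chernoff bounds, $\good$ fails with probability at most $e^{-r}$. We will also use this case of Bernstein's inequality: a sum of independent terms in $[-1,1]$ with total variance at most $4r^{12}$ is within $r^7$ of its mean, except with probability $e^{-\Omega(r^2)}$.

\subsection{What the Mechanism Can Find}

The next two lemmas share an argument. We specify a \emph{view}, which includes $v$, and a simulator that answers queries from the view alone. Run the mechanism against the simulator, halting it after $e^{r/2}$ queries. Given the view and the coins, its queries and its output are fixed. Suppose that, for every view consistent with $\good$, each of the following has conditional probability at most $e^{-r}$:
\begin{itemize}
\item $\good$ holds and the simulator answers a given query wrongly;
\item $\good$ holds and a given set is of a specified kind.
\end{itemize}
The real and simulated runs agree until the first wrong answer. So by a union bound and Markov's inequality, the real output is of the specified kind with probability at most
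\[
\Pr[\neg\good]+(e^{r/2}+1)e^{-r}+e^{-r/4}=o(1/r).
\]

\begin{lemma}\label{l:low}
If $\theta=1/2$, the mechanism's output is of kind (ii) with probability $o(1/r)$.
\end{lemma}

\begin{proof}
The view is $(v,S,K)$. Given the view, each agent of $K$ lies in $K_1$ with probability $1/2$, and each agent of $S\setminus K$ lies in $R$ with probability $1/(1+r^3)$. These events are independent.

The simulator runs $\alg$ as though every profile were balanced. This needs only $S$ and $K$, since they determine $\OPT(u)$, and since $C^+$ is of kind (i) whenever it is of kind (ii). For a fixed $u$, both $w(K_1)-w(K_2)$ and $w(R)-r^{-3}w(P)$ have mean zero. Their variances are at most $|K|\le4r^{12}$ and $r^{-3}|S|\le2r^{12}$. So $u$ is balanced except with probability $e^{-\Omega(r^2)}$.

The simulator declares a set feasible if it is of kind (i) or (iii), and so errs only on sets of kind (ii). Fix $Z$ and let $D=(S\setminus K)\setminus Z$, which the view determines. If $Z$ is of kind (ii) and $\good$ holds, then $D\subseteq R$ and $|D|\ge|R|-r\ge r$. This has probability at most $r^{-3r}$.
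\end{proof}

\begin{lemma}\label{l:high}
If $\theta=1/2+r^{-2}$, the mechanism's output is of kind (iii) with probability $o(1/r)$.
\end{lemma}

\begin{proof}
The view is $(v,P)$. Given the view, the agents outside $P$ are placed independently. By Bayes' rule there are numbers $a_1\le r^{-14}$ and $a_0\le r^{-18}$ such that the probabilities are as follows.
\[
\begin{array}{c|ccc}
 &R&K_2&K_1\\\hline
v_i=1&a_1&a_1&(1+2r^{-2})a_1\\
v_i=0&a_0&a_0&(1-2r^{-2})a_0
\end{array}
\]

\emph{Feasibility queries.} Call $Z$ \emph{visible} if $Z=X\cup Y$, where $|Y|\le s$ and $X$ is empty, a block, or $P$. The simulator declares exactly the visible sets feasible. Outside $P$, a visible set has at most $2s$ agents of value one and at most $2r^{17}$ agents in all. Hence $\E|Z\cap(R\cup K)|\le8+8/r$, and $Z$ is feasible except with probability $e^{-2r}$.

A feasible set that is not visible is of kind (iii). On $\good$, a set $Z$ of kind (iii) has $|Z|\le3r^{15}$ and $|Z\cap K|\ge r^{12}$. A fixed set of that size has $\E|Z\cap K|\le12r$, so this too has probability at most $e^{-2r}$.

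\emph{Queries to $\alg$.} The simulator returns the proposal of Step~2, which the view determines. Fix $u$. That proposal is visible, so it is feasible except with probability $e^{-2r}$. On $\good$, Lemma~\ref{l:val} gives
\begin{equation}\label{e:SP}
\val(S)\le\val(P)+6r^{12}t\le\val(P)+b/r.
\end{equation}
If the proposal is $C^+$, it follows that $\OPT(u)\le(1+2/r)b$. If it is $P^+$, then $\val(P)>b$ and $\OPT(u)\le(1+1/r)\val(P)$. Either way it passes the welfare check in Step~3. It remains to show that Step~1 makes the same proposal when $u$ is balanced.

For $j\in\{0,1\}$ let $\alpha_j=a_j\sum_{i\notin P:\,v_i=j}w_i$. Then $\alpha_1\le2r^{12}$ and $\alpha_0\le r^{12}$. Also $t\alpha_0\le r^{-18}\sum_iu_i\le r^{-5}b$. Both $w(R)$ and $w(K_2)$ have mean $\alpha_0+\alpha_1$, and the mean of $w(K_1)$ is $\alpha_0+\alpha_1+2r^{-2}(\alpha_1-\alpha_0)$. Each variance is at most the corresponding mean, which is at most $4r^{12}$. So all three sums are within $r^7$ of their means, except with probability $e^{-\Omega(r^2)}$.

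Suppose this holds and $u$ is balanced. The first balance condition gives $2r^{-2}(\alpha_1-\alpha_0)\le3r^7$. The second then gives
\[
r^{-3}w(P)\le\alpha_0+\alpha_1+2r^7\le2\alpha_0+2r^9.
\]
Therefore $t\,w(P)\le2r^{-2}b+2r^{12}t\le4r^{-2}b$. By Lemma~\ref{l:val}, $\val(P)\le(1+1/r)b$, and by~\eqref{e:SP}, $\val(S)\le(1+2/r)b$. So Steps~1 and~2 both propose $C^+$.
\end{proof}

\subsection{What Monotonicity Requires}

Let $p(\theta)$ be the probability that the mechanism's output is of kind (iii).

\begin{lemma}\label{l:russo}
If the mechanism is IC, then $p'(\theta)\ge-2r$ for $1/2\le\theta<1$.
\end{lemma}

\begin{proof}
The distribution of the setting does not depend on $\theta$, so fix a setting. Let $G(v)$ be the probability of an output of kind (iii) on bids $v$. An agent $j\in K_1$ is served with probability $G(v)+y_j(v)$, where $y_j(v)$ accounts for all other outputs. Those outputs contain at most $r$ agents of $K$, so $\sum_{j\in K_1}y_j(v)\le r$. By Theorem~\ref{t:myerson}, $G(1,v_{-j})-G(0,v_{-j})\ge-y_j(1,v_{-j})$. Differentiating the product distribution,
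\[
\frac{d}{d\theta}\E[G(v)]=\sum_{j\in K_1}\E\big[G(1,v_{-j})-G(0,v_{-j})\big]
\ge-\frac1\theta\,\E\Big[\sum_{j\in K_1}v_jy_j(v)\Big]\ge-2r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:query}]
Lemmas~\ref{l:high} and~\ref{l:russo} give $p(1/2)\le(2+o(1))/r$. Take $\theta=1/2$. On $\good$ we have $\OPT(v)\ge v(P)\ge r^{15}/3$, so a set of kind (i) has welfare at most $2s\le6\OPT(v)/r$. With Lemma~\ref{l:low}, the expectation of $\mech(v)/\OPT(v)$ conditioned on $\good$ is at most $(8+o(1))/r$. Some setting and profile therefore have ratio at most $9/r$.
\end{proof}

\section{Separation: An Explicit Problem}\label{s:explicit}

Finally we remove the oracles. The mechanism receives a full description of the feasibility constraint and may be designed specifically for it.

\begin{theorem}\label{t:explicit}
For every $c<1/4$ there is a single-parameter feasibility problem, with feasibility decidable in polynomial time, such that:
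\begin{enumerate}
\item it has a polynomial-time worst-case $(1+n^{-\Omega(1)})$-approximation algorithm;
\item for every product prior, it has a polynomial-time BIC mechanism that is a worst-case $(1+n^{-\Omega(1)})$-approximation;
\item unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time IC mechanism is a worst-case $n^c$-approximation.
\end{enumerate}
\end{theorem}

We encode the satisfying assignments of a formula as allocations. Such an allocation is worth finding only when the bids are concentrated on its codeword, and in that case the bids reveal it. An IC mechanism that uses it there must go on using it as the other bids rise, until the bids reveal nothing.

We rely on two published results. Guruswami and Sudan~\cite{GS} show that, given $N$ distinct points of $\mathbb F_q^2$ (first coordinates may repeat) and a degree bound $D\ge1$, one can list in time polynomial in $N$ and $q$ all polynomials of degree at most $D$ whose graphs contain more than $\sqrt{DN}$ of the points. Valiant and Vazirani~\cite{VV} show that $\mathrm{NP}=\mathrm{RP}$ if a randomized polynomial-time algorithm always rejects unsatisfiable formulas and accepts uniquely satisfiable ones with probability at least $1/2$.

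\subsection{The Problem}

Fix an integer $d\ge1$ with $d/(4d+6)>c$. An instance is a Boolean formula on $r\ge4$ variables. Let $m=r^d$, and let $q$ be the least prime that is at least $2r^3m^2$. The agents are the $n=q^2$ points of $\mathbb F_q^2$, with values in $[1/q,1]$. Then $n=\Theta(r^{4d+6})$, so $n^c\le m/6$ for large $r$.

For $a\in\{0,1\}^r$, let $V_a$ be the graph of the polynomial $\sum_{j=1}^ra_jz^{j-1}$, a set of $q$ agents. The feasible allocations are:
\begin{itemize}
\item $x^{\mathrm{lo}}$, which gives every agent $\frac1m$;
\item $x^{\mathrm{hi}}$, which gives every agent $\frac1m+\frac1{rm^2}$;
\item for each satisfying assignment $a$, the allocation $x^a$, which gives $1$ to the agents of $V_a$ and $\frac1m+\frac1{rm}$ to all others.
\end{itemize}
Feasibility can be checked by interpolating a polynomial and evaluating the formula.

\begin{lemma}\label{l:decode}
There is a polynomial-time algorithm that always returns a feasible allocation, and has welfare at least $\OPT(u)/(1+2/r)$ on every $u\in[0,1]^n$ with $\sum_iu_i\ge q/2$.
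\end{lemma}

\begin{proof}
There are at most $n$ distinct non-empty level sets $U_z=\{i:u_i\ge z\}$. Run the Guruswami--Sudan algorithm on each, with $D=r-1$, and keep the polynomials that encode satisfying assignments. Return the best of their allocations and $x^{\mathrm{lo}}$.

Let $L=\sum_iu_i$ and let $a$ be a satisfying assignment. If $u(V_a)<L/(rm)$, then $u\cdot x^a\le(1+2/r)L/m=(1+2/r)\,u\cdot x^{\mathrm{lo}}$. Otherwise,
\[
\int_0^1|U_z\cap V_a|\,dz=u(V_a)\ge\frac{L+q/2}{2rm}=\int_0^1\frac{|U_z|+q/2}{2rm}\,dz.
\]
So for some $z$ the set $U_z$ is non-empty and
\[
|U_z\cap V_a|\ge\frac{|U_z|+q/2}{2rm}\ge\frac{\sqrt{|U_z|\,q/2}}{rm}\ge\sqrt{r|U_z|}.
\]
In this case the algorithm finds $a$.
\end{proof}

\begin{lemma}\label{l:unique}
Suppose the formula has exactly one satisfying assignment $a$, and $\mech$ is an IC worst-case $(m/6)$-approximation. Then on the all-ones profile $\mech$ outputs $x^a$ with probability at least $1/m$.
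\end{lemma}

\begin{proof}
Let $v$ be $1$ on $V_a$ and $1/q$ elsewhere. Then $\sum_iv_i\le2q$ and $\OPT(v)\ge q$. So $x^{\mathrm{lo}}$ and $x^{\mathrm{hi}}$ each have welfare at most $4\OPT(v)/m$, and $\mech$ must output $x^a$ at $v$ with probability at least $2/m$.

Each of the three feasible allocations is constant outside $V_a$. At any profile, the agents outside $V_a$ therefore have a common expected allocation, which we call $\ell$. Raise their values to one, one agent at a time. By Theorem~\ref{t:myerson}, no step decreases $\ell$. If $p$ is the probability of $x^a$ at the all-ones profile, then
\[
\frac1m+\frac2{rm^2}\le\ell(v)\le\ell(\mathbf 1)\le\frac1m+\frac1{rm^2}+\frac p{rm}.
\]
Hence $p\ge1/m$.
\end{proof}

\subsection{The Gap}

\begin{proof}[Proof of Theorem~\ref{t:explicit}]
Every profile in $[1/q,1]^n$ has total value at least $q$, so Lemma~\ref{l:decode} gives the first claim.

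For the second, apply Theorem~\ref{t:cont} with $S^i=x^{\mathrm{hi}}$, $T^i=x^{\mathrm{lo}}$, $\sigma=1/(rm^2)$, $C=0$, $\eps=1/r$, and $B=\lceil\log_2q\rceil$. Since every $v_i\ge1/n$, the profile $u$ in that theorem satisfies $u\ge(1-2/r)v$. In particular $\sum_iu_i\ge q/2$, so Lemma~\ref{l:decode} applies and $\mech(v)\ge(1-O(1/r))\OPT(v)$.

For the third, suppose such an IC mechanism exists. Given a formula, make $r$ large enough by adding variables that are forced to be false. Run the mechanism $m$ times on the all-ones profile, and accept if it ever returns an allocation other than $x^{\mathrm{lo}}$ or $x^{\mathrm{hi}}$. An unsatisfiable formula is never accepted. By Lemma~\ref{l:unique}, a uniquely satisfiable one is accepted with probability at least $1-1/e$. Hence $\mathrm{NP}=\mathrm{RP}$. The same holds if the mechanism's running time is polynomial only in expectation, since we may halt the whole test at ten times the bound on its expected time.
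\end{proof}

\section{Conclusions}\label{s:conc}

The passage from IC to BIC has usually been accompanied by a passage from worst-case to average-case welfare. Our reduction shows that the second concession is unnecessary: the prior is needed only to describe what the agents believe. Our separations show that, for worst-case welfare, the first is necessary even when each agent holds a single number. Three questions are not settled here.

\begin{enumerate}
\item Both separations rely on the mechanism being unable to withhold service from an individual agent. \emph{In downward-closed settings, does every worst-case $\beta$-approximation yield a polynomial-time IC worst-case $O(\beta)$-approximation?}

\item Theorem~\ref{t:query} has binary allocations and unrestricted values but uses oracles. Theorem~\ref{t:explicit} is explicit but has divisible allocations and values bounded below. \emph{Is there an explicit binary problem with a gap under a standard complexity assumption?}

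\item Our hard profiles depend on structure hidden from the mechanism, so the lower bounds say nothing about expected welfare under a known prior. Gergatsouli et al.~\cite{GLT} conjecture that the following has a negative answer. \emph{Is there a polynomial-time IC reduction that approximately preserves expected welfare?}
\end{enumerate}

\end{document}
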